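\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\eps}{\epsilon}

\title[The stable manifold of the catenoid]{The stable manifold of the catenoid for the hyperbolic vanishing mean curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

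\begin{document}

\begin{abstract}
We consider the $n$-dimensional catenoid as a static solution of the hyperbolic vanishing mean curvature equation, with no symmetry imposed on the perturbation. Let $n\ge3$. In a Sobolev space with a single weight $r^w$, $w>\frac12$, we construct a $C^k$ hypersurface of initial data whose solutions are global and converge to a boosted and translated catenoid. Every other nearby solution leaves a fixed neighborhood of the family of catenoids. Earlier results treated compactly supported perturbations and gave neither uniqueness nor regularity of the stable set.

We also show that the range $n\geq3$ cannot be enlarged. For $n=2$ there is an open set of compactly supported perturbations, accumulating at the catenoid, for which convergence to a boosted and translated catenoid is impossible. If such a solution keeps the shape of the catenoid, its neck must drift at the rate $t/\log t$. Finally, for $n=3$ the exponent $\frac12$ is sharp for the estimate on the final position.
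\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A minimal hypersurface of Euclidean space, left at rest, is a static solution of the \emph{hyperbolic vanishing mean curvature} (HVMC) equation. The catenoid is the basic curved example, and it has exactly one unstable direction. In each dimension $n\ge3$ it is known that a small compactly supported perturbation can be corrected along this direction so that the solution converges to a boosted and translated catenoid \cite{LOS,OS,Ta}. These works leave open whether the correction is unique, whether the corrected data form a manifold, and whether the same statement holds for $n=2$.

We answer the first two questions positively, for all $n\ge3$ at once and for a much larger class of data (Theorem~\ref{thm:main}). We answer the third negatively (Theorem~\ref{thm:2d}). The proofs do not use the earlier stability theorems.

\subsection{Stability Problems for the HVMC Equation}
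A solution of the HVMC equation is a timelike hypersurface $\cM\subset\R^{1+(n+1)}$ with zero mean curvature. We write $(t,x,z)\in\R\times\R^n\times\R$ for the ambient coordinates and $\cM_t$ for the slice at time $t$.

Hyperplanes are stable by the work of Brendle \cite{Br} and Lindblad \cite{Li}. The study of the catenoid began with Krieger--Lindblad \cite{KL}. Donninger--Krieger--Szeftel--Wong \cite{DKSW} constructed a Lipschitz stable manifold of codimension one for $n=2$, in a symmetry class which excludes the translation modes. Without symmetry, codimension one stability was proved by L\"uhrmann--Oh--Shahshahani \cite{LOS} for $n\geq5$, by Oh--Shahshahani \cite{OS} for $n=3$, and by Tang \cite{Ta} for $n=4$. These three theorems are stated for compactly supported perturbations, although \cite{LOS,OS} remark that sufficiently fast decay would do. The correction is found there by a shooting argument, which gives no information on its uniqueness or its dependence on the data.

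\subsection{The Catenoid and the Initial Data}
The catenoid $\Sigma$ consists of the points $(r(s)\Theta,z(s))$ with $s\in\R$ and $\Theta\in\mathbb S^{n-1}$, where $r$ is even and nonconstant, $z$ is odd, and
\[
r(0)=1,\qquad (r')^2=1-r^{2-2n},\qquad z'=r^{1-n}.
\]
Its unit normal is $\nu=(r^{1-n}\Theta,-r')$, and its ends are graphs $z=\pm Q(x)$. The Jacobi operator is
\[
L=\Delta_\Sigma+|\II|^2,\qquad |\II|^2=n(n-1)r^{-2n}.
\]
Horizontal translations give the zero modes $e_j=r^{1-n}\Theta^j$, and we write $e=(e_1,\dots,e_n)$. There is one positive eigenvalue $\mu^2$, with normalized eigenfunction $\varphi_\mu>0$. For $a,\ell\in\R^n$ with $|\ell|<1$, the boosted and translated catenoid $\cC_{a,\ell}$ has the slices
\[
\cC_{a,\ell}(t)=a+\ell t+B_\ell^{-1}\Sigma ,
\]
where $B_\ell$ stretches the direction of $\ell$ by the factor $(1-|\ell|^2)^{-1/2}$.

Fix a rotationally symmetric vectorfield $N$ along $\Sigma$ with $N\cdot\nu=1$, equal to $\nu$ for $r\le2$ and vertical for $r\geq3$. Nearby hypersurfaces are graphs $\Sigma[\psi]=\{y+\psi(y)N(y):y\in\Sigma\}$. Let $\nu_\psi$ be the unit normal of the graph, $\mathsf n=N\cdot\nu_\psi$, and let $\mathsf a$ be the ratio of its area element to that of $\Sigma$. A graph moving with normal velocity $V$ has the canonical momentum
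\[
\pi=\mathsf a\mathsf nV(1-V^2)^{-1/2},
\]
which agrees with $\partial_t\psi$ to first order. We use $(\psi,\pi)$ as the Cauchy data. Put
\[
D\psi=(\nabla\psi,r^{1-n}\psi),\qquad \|u\|_{H^{k,c}}=\|r^cu\|_{H^k(\Sigma)},\qquad L^{2,c}=H^{0,c}.
\]
The data space $\cZ$ consists of the pairs with $\psi\in\dot H^1(\Sigma)$ and
\[
\|(\psi,\pi)\|_{\cZ}:=\|(D\psi,\pi)\|_{H^{M_0,w}}<\infty .
\]
With $\jap{\cdot,\cdot}$ the $L^2(\Sigma)$ pairing, the unstable and stable coordinates, the unstable direction, and its complement are
\[
\alpha_\pm(\psi,\pi)=\tfrac1{2\mu}\jap{\pi\pm\mu\psi,\varphi_\mu},\qquad Z=(\varphi_\mu,\mu\varphi_\mu),\qquad \cZ_0=\cZ\cap\ker\alpha_+ .
\]
The Euclidean Hausdorff distance is denoted by $\dH$.

\subsection{Statement of the Main Results}

\begin{theorem}\label{thm:main}
Let $n\ge3$, $\frac12<w\le\frac23$, $0<\vartheta<w-\frac12$ and $k\geq1$. There are $M_0\in\mathbb N$, $\delta>0$, $\eps_0\in(0,\delta^2]$, and a $C^k$ function $h$ on $\{f\in\cZ_0:\|f\|_\cZ<\eps_0\}$ with $|h(f)|\lesssim\|f\|_\cZ^2$, such that the following holds. Let $\cM$ be the solution with data $f+bZ$, where $f$ is in this ball and $|b|<\eps_0$.
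\begin{enumerate}
\item[(i)] If $b=h(f)$, then $\cM$ exists for all $t\geq0$, and there are $a_0,\ell_0\in\R^n$ with
\begin{equation}\label{eq:conv}
|a_0|+|\ell_0|\lesssim\|f\|_\cZ,\qquad \dH\big(\cM_t,\cC_{a_0,\ell_0}(t)\big)\lesssim\|f\|_\cZ\,\jap t^{-\vartheta}.
\end{equation}
\item[(ii)] If $\pm(b-h(f))>0$, then $\cM$ exists up to a time
\[
T=(\mu+O(\delta))^{-1}\log\frac{\delta}{|b-h(f)|}
\]
at which $\cM_T$ is a horizontal translate of a graph $\Sigma[\psi]$ with $\|\psi\mp\delta\varphi_\mu\|_{C^1}\lesssim\delta^2$. In particular $\dH(\cM_T,\cC_{a,\ell}(T))\gtrsim\delta$ for all $a,\ell$.
\end{enumerate}
The implicit constants do not depend on $\delta$.
\end{theorem}

For the second theorem let $n=2$. By a \emph{compactly supported perturbation} we mean a smooth solution given by a proper embedding of $[0,\infty)\times\Sigma$ which preserves $t$ and, for some $R_0$, agrees with the static catenoid for $r\geq R_0+t$. By finite speed of propagation, the last condition follows from the same condition on the data. Let $\nu_t'$ be the horizontal part of the unit normal of $\cM_t$. The excess energy and the momentum are the conserved quantities
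\[
E=\int_{\cM_t\cap\{r\le R\}}\frac{dA}{\sqrt{1-V^2}}-\operatorname{area}(\Sigma\cap\{r\le R\}),\qquad \mathbf P=\int_{\cM_t}\frac{V\nu_t'\,dA}{\sqrt{1-V^2}},\qquad R\geq R_0+t .
\]

\begin{theorem}\label{thm:2d}
Let $n=2$. There are absolute constants $d_0,C>0$ with the following property. If $\cM$ is a compactly supported perturbation and $d(t):=\dH(\cM_t,\Sigma+\xi(t))\le d_0$ along a sequence $t\to\infty$, with $\xi(t)\in\R^2$, then along this sequence
\begin{equation}\label{eq:drift}
\Big|\,|\mathbb S^1|\,\frac{\log t}{t}\,\xi(t)-\mathbf P\Big|\le E+Cd(t)+o(1).
\end{equation}
If $|\mathbf P|>E$, then $\liminf_{t\to\infty}\dH(\cM_t,\cC_{a,\ell}(t))>0$ for all $a,\ell$.
\end{theorem}

\begin{proposition}\label{prop:sharp}
Let $n=3$ and $w'\le\frac12$. The bound $|a_0|\lesssim\|f\|_\cZ$ in \eqref{eq:conv} becomes false if the weight $w$ on the right-hand side is replaced by $w'$. It fails already for arbitrarily small $f\in C_c^\infty$.
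\end{proposition}

Several comments are in order.
\begin{itemize}
\item[\textbf{1.}] Theorem~\ref{thm:main} restricts to any larger weight $w$. Near the origin, the stable hypersurface meets each line with a fixed transversal direction in exactly one point. Hence, for small amplitude, the correction in \cite{LOS,OS,Ta} is unique and is a $C^k$ function of the data.
\item[\textbf{2.}] The rate in \eqref{eq:conv} is slow, as are the decay rates of the data. For compactly supported data the papers \cite{LOS,OS,Ta} prove faster rates, which we do not reprove. By (ii), their solutions are the ones in (i).
\item[\textbf{3.}] For $n=2$ and compactly supported data $\eps(\psi_0,\pi_0)$ one has $E=O(\eps^2)$ and $\mathbf P=\eps\jap{\pi_0,e}+O(\eps^2)$. A compactly supported radial correction of size $O(\eps)$ changes neither formula. So if $\jap{\pi_0,e}\neq0$ and $\eps$ is small, no such correction yields convergence, and the main theorem of \cite{LOS} is false for $n=2$.
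\item[\textbf{4.}] We do not prove global existence for $n=2$, nor for $w\le\frac12$. We do not decide whether the exponent $\frac12$ is sharp for $n\geq4$.
\end{itemize}

\subsection{Overall Scheme}
The arguments of \cite{LOS,OS,Ta} require twice integrable decay of the derivatives of the modulation parameters. This forces strong pointwise decay and a moving hyperboloidal foliation. We need only that the velocity of the neck, in its final rest frame, be once integrable.
\begin{enumerate}
\item \emph{Choice of frame.} The final position, the final velocity and the unstable coefficient are $2n+1$ unknown constants. We select them by a degree argument and then work on flat time slices. Related topological selections appear in \cite{CMM}, and final parameters are treated as unknowns in \cite{HV}.
\item \emph{Modulation.} Only the position is modulated, using a localized orthogonality condition as in \cite{LOS}. The velocity is recovered from a momentum whose time derivative is quadratic and localized.
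\item \emph{Local energy decay.} A single estimate on the static catenoid is used, with a time weight $\jap t^\sigma$, $\sigma>\frac12$. The zero modes are handled by the Darboux transform, an idea that we take from \cite{OS}. The estimate loses derivatives, which are recovered by interpolation with a bounded high energy, in the manner of \cite{KP}.
\item \emph{The stable manifold.} We use invariant cones, as in \cite{BJ,NS}. Two stable solutions drift apart linearly in time, so they can be compared only on a finite interval. This is enough, because the unstable mode grows exponentially.
\end{enumerate}
Theorem~\ref{thm:2d} comes from the conservation law for boosts, combined with a calibration of the ends.

\subsection{Outline of the Paper}
Section~\ref{sec:prelim} contains the first order formulation and the local theory. In Section~\ref{sec:boot} we state the bootstrap proposition and use it to construct stable solutions. The proposition is proved in Sections~\ref{sec:led} and~\ref{sec:close}. Section~\ref{sec:manifold} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:sharp} proves Theorem~\ref{thm:2d} and Proposition~\ref{prop:sharp}.

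\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Conventions}
Until Section~\ref{sec:sharp} we assume $n\geq3$. Fix $\sigma\geq\frac12+\vartheta$ and $\theta\in(0,\frac19]$ such that
\begin{equation}\label{eq:exponents}
\tfrac12<\sigma<w\le\tfrac23,\qquad 2\sigma-w-3\theta>\tfrac12 .
\end{equation}
The number of derivatives lost in Section~\ref{sec:led} is $K=K(n)$. In Section~\ref{sec:manifold} we use $j=2k+2n+2$. We take $M$ even with $\theta M\geq K+n+2$ and $M\geq j+n+4$, and set $M_0=M+n+6$.

On $\R^n$ we write $r=\jap x$. On the ends of $\Sigma$ we use $x$ as a coordinate and put $c=(1+|\nabla Q|^2)^{1/2}$. We fix a nonzero radial cutoff $\chi\geq0$ on $\Sigma$, supported in $r\le2$. By Hardy's inequality, $\|D\psi\|_{L^2}\simeq\|\nabla\psi\|_{L^2}$ on $\dot H^1$.

\subsection{The Jacobi Operator}
For a function $u(s)$ let $\dv u=r^{1-n}\partial_s(r^{n-1}u)$. Since $r''=(n-1)r^{1-2n}$, a direct computation gives the Darboux factorization
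\begin{equation}\label{eq:darboux}
L(u\Theta^i)=(\partial_s\dv u)\,\Theta^i,\qquad \Delta_\Sigma u=\dv\partial_su .
\end{equation}

\begin{lemma}\label{lem:spec}
The operator $L$ has exactly one positive eigenvalue. It is simple, and $\varphi_\mu$ is radial, even and exponentially decaying. The kernel of $L$ in $\dot H^1$ is spanned by $e_1,\dots,e_n$. With $\psi^\perp=\psi-\jap{\psi,\varphi_\mu}\varphi_\mu$,
\begin{equation}\label{eq:coercive}
\|D\psi\|_{L^2}^2\lesssim-\jap{L\psi^\perp,\psi^\perp}+\jap{\psi,\varphi_\mu}^2+|\jap{\psi,\chi e}|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The catenoid has Morse index one \cite{TZ}, and $\varphi_\mu$ is the ground state. By \eqref{eq:darboux}, on harmonics of degree $l\geq1$ the quadratic form of $-L$ is
\[
\|\dv u\|^2+\big(l(l+n-2)-(n-1)\big)\|u/r\|^2 .
\]
It vanishes only if $l=1$ and $u$ is a multiple of $r^{1-n}$. The radial Jacobi fields are spanned by $r'$ and $y\cdot\nu=r^{2-n}-zr'$. As $s\to\pm\infty$ these tend to $\pm1$ and $-z(+\infty)\ne0$, so no nontrivial combination lies in $\dot H^1$. The potential is a compact perturbation of the Dirichlet form, and \eqref{eq:coercive} follows.
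\end{proof}

\subsection{First Order Formulation}
For $\cM_t=\Sigma[\psi(t)]$ we have $V=\mathsf n\psi_t$, and the Lagrangian is $-\mathsf a\sqrt{1-V^2}$. Its Legendre transform is $\cH=(\mathsf a^2+\mathsf n^{-2}\pi^2)^{1/2}$. This is a smooth function of $y\in\Sigma$ and $P=(q,\pi)$, where $q=D\psi$, and it is even in $\pi$. The HVMC equation reads
\begin{equation}\label{eq:ham}
\psi_t=\cH_\pi(P),\qquad \pi_t=-D^*\cH_q(P).
\end{equation}
Primes on $\cH$ denote derivatives in $P$. On the ends,
\[
\cH=c^{-1}\sqrt{(1+|G|^2)(1+\pi^2)},\qquad G=\nabla(Q-c\psi).
\]
The square root is even in $(G,\pi)$, and $G=O(r^{1-n}+|q|)$. So for small $P$ all derivatives of $\cH'$ are bounded, and
\begin{equation}\label{eq:cubic}
|\nabla_y^i\cH'''(P)|\lesssim_i r^{1-n}+|P| .
\end{equation}

For a symmetric matrix $A(t,y)$ and $W=(D\psi,\pi)$, consider the linear system
\begin{equation}\label{eq:lin}
\psi_t=(AW)_\pi+G_1,\qquad \pi_t=-D^*(AW)_q+G_2 .
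\end{equation}
Its solutions satisfy
\begin{equation}\label{eq:energy}
\frac{d}{dt}\int A(W,W)=\int A_t(W,W)+2\int A\big(W,(DG_1,G_2)\big).
\end{equation}
Let $A_0=\cH''(0)$. By the second variation formula, for $A=A_0$ the homogeneous system is $\psi_t=\pi$, $\pi_t=L\psi$, and $\int A_0(W,W)=\|\pi\|^2-\jap{L\psi,\psi}$.

For small $\xi\in\R^n$ define $\Psi_\xi$ by $\Sigma[\Psi_\xi]=\Sigma+\xi$, and put $e_\xi=\partial_\xi\Psi_\xi$. Then $(\Psi_\xi,0)$ is a static solution, $e_\xi|_{\xi=0}=e$, and
\begin{equation}\label{eq:Psi}
|\partial_\xi^l\nabla^i\Psi_\xi|\lesssim r^{2-n-l-i}\quad(l\geq1),\qquad D^*\big(\cH_{qq}(D\Psi_\xi,0)De_\xi\big)=0 .
\end{equation}

\subsection{Local Existence}
We use the standard theory of quasilinear wave equations \cite{HKM}. If $P(0)\in H^i$ with $i>\frac n2+2$, then \eqref{eq:ham} has a unique solution with $P\in C_tH^i$, which depends continuously on the data. It continues as long as $P$ stays small in $W^{1,\infty}$. Polynomial weights propagate on bounded time intervals.

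To change the Lorentz frame we need the solution in a larger region, as in the boost problem of \cite{CO}. Below, $\partial$ denotes spacetime derivatives.

\begin{lemma}\label{lem:boost}
If the data have small norm $\eps$ in $\cZ$, the solution exists as a graph on $\Omega=\{|t|\le1+r/10\}$. There $|\partial^i\psi|\lesssim\eps r^{-w}$ for $i\le M_0-n$. On the part of a hyperplane $\{t=-\ell\cdot x\}$, $|\ell|\le\frac1{20}$, which lies over the ends,
\[
\|r^{w-1}\psi\|_{L^2}+\sum_{i\le M_0}\|r^w\partial^i\partial\psi\|_{L^2}\lesssim\eps .
\]
\end{lemma}
\begin{proof}
The local theory covers any bounded part of $\Omega$. On an end, $u=-c\psi$ satisfies
\[
g^{\alpha\beta}(\partial Q+\partial u)\,\partial_\alpha\partial_\beta u=-\big(g^{\alpha\beta}(\partial Q+\partial u)-g^{\alpha\beta}(\partial Q)\big)\partial_\alpha\partial_\beta Q,
\]
where $g(\cdot)$ differs from the Minkowski metric by terms which vanish quadratically. For large dyadic $R$ consider the region
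\[
\{\tfrac R2+2|t|\le|x|\le4R-2|t|,\ |t|\le\tfrac R4\},
\]
whose lateral boundary is spacelike. Let $\mathsf e(t)$ be the energy norm of $\partial^{\le M_0}u$ on its slices. By Sobolev and Moser estimates, $\mathsf e$ grows at a rate at most $C(R^{-n}+\mathsf e^2)\mathsf e$. Initially $\mathsf e(0)\le\eps_RR^{-w}$ with $\sum\eps_R^2\lesssim\eps^2$. Since $2w>1$, we get $\mathsf e(t)\lesssim\eps_RR^{-w}$ for $|t|\le R/4$. The same energy identity bounds the flux through the hyperplane.

Hardy's inequality at $t=0$ and integration in $t$ bound the $L^2$ norm of $u$, on the slices and on the hyperplane, by $\eps_RR^{1-w}$, after enlarging $\eps_R$. Summation over $R$ and the Sobolev inequality finish the proof.
\end{proof}

\section{The Bootstrap Argument and the Construction of Stable Solutions}\label{sec:boot}

\subsection{Modulation and the Bootstrap Proposition}
For a small solution of \eqref{eq:ham}, the implicit function theorem determines $\xi(t)$ such that
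\[
\psi=\Psi_\xi+\phi,\qquad \jap{\phi,\chi e}=0 .
\]
We put
\[
U=(D\phi,\pi),\qquad v=\dot\xi,\qquad m=\jap{\pi,e_\xi},\qquad \alpha=\alpha_+(\phi,\pi).
\]
With $\varpi=\jap t^{\sigma-1/4}\jap{t+r}^{1/4}$, the bootstrap norm is
\[
\cN(T)=\sup_{[0,T]}\big(|\xi|+\|U\|_{H^M}+\|\varpi U\|_{L^6}\big)+\|\jap t^\sigma r^{-5/4}U\|_{L^2([0,T]\times\Sigma)} .
\]

When $n=3$, a boost produces a tail which just fails to lie in $\cZ$. To describe it, let $\chi_1$ vanish on $(-\infty,5]$ and equal one on $[6,\infty)$, and define on each end
\[
\Gamma_\ell(t,x)=\chi_1(|x|-t)\big(|B_\ell(x-\ell t)|^{-1}-|x|^{-1}\big).
\]
For $n\geq4$ set $\Gamma_\ell=0$. We shall consider data of the form
\begin{equation}\label{eq:data}
(\phi,\pi)(0)=(\Gamma_\ell,\partial_t\Gamma_\ell)(0)+(\phi_0,\pi_0),\qquad \mathfrak d_i:=|\ell|+\|(D\phi_0,\pi_0)\|_{H^{i,w}},\qquad|\ell|\le\tfrac1{20}.
\end{equation}

\begin{proposition}\label{prop:boot}
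Suppose a solution on $[0,T]$ has data of the form \eqref{eq:data}, that $\cN(T)\le\rho$ with $\rho$ small, and that
\begin{equation}\label{eq:terminal}
\xi(T)=0,\qquad m(T)=0,\qquad\alpha(T)=0 .
\end{equation}
Then, uniformly in $T$,
\[
\cN(T)+\sup\jap{t+r}^\sigma|\phi|+\sup\jap t^{\sigma-\frac12}|\xi|\lesssim\mathfrak d_M+\rho^2,\qquad |m(0)|+|\alpha(0)|\lesssim\rho^2 .
\]
\end{proposition}

\subsection{Existence of Stable Solutions}
Assuming Proposition~\ref{prop:boot}, we prove the following.

\begin{proposition}\label{prop:exist}
Let $f\in\cZ_0$ have small norm $\eps$. There is $b=O(\eps)$ such that the solution with data $f+bZ$ is global and satisfies \eqref{eq:conv}. Moreover $\cM_t=\ell_0t+\Sigma[\psi(t)]$, where the spacetime $C^{j+3}$ norm of $\psi$ is $O(\eps)$.
\end{proposition}
\begin{proof}
We may assume $\eps>0$. Let $\rho=\sqrt\eps$ and $p=(a,\ell,b)$ with $|p|\le\rho$. Solve the equation on $\Omega$ with data $f+bZ$, and apply the Poincar\'e transformation
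\[
(t,x,z)\mapsto\big(\gamma(t+\ell\cdot x),\ a+B_\ell x+\gamma\ell t,\ z\big),\qquad\gamma=(1-|\ell|^2)^{-1/2},
\]
which maps $\cC_{0,0}$ to $\cC_{a,\ell}$. Let $(\psi^p,\pi^p)$ be the solution of \eqref{eq:ham} whose data are induced by the image on $\{t=0\}$.

\emph{Step 1: the data.} Near $t=0$, the function $\psi^p$ is the sum of the graph function $\Psi^{a,\ell}$ of $\cC_{a,\ell}$ and a remainder. By Lemma~\ref{lem:boost}, the remainder has weighted norm $O(\eps+|b|)$, with at least $M+2$ derivatives. On the ends,
\[
c\,(\Psi^{a,\ell}-\Psi_a)=Q(x-a)-Q(B_\ell(x-a-\ell t)).
\]
Near $t=0$ this is a symbol of order $2-n$ and size $O(|\ell|)$. For $n\geq4$ its spacetime gradient lies in $H^{M+2,w}$, because $w<1$. For $n=3$ we have $Q=\mathrm{const}-|x|^{-1}+O(|x|^{-5})$, so the same is true after $\Gamma_\ell$ is subtracted. Also $\pi-\psi_t=O(r^{1-n}|P|^2+|P|^3)$. Together with \eqref{eq:Psi}, this shows that the data have the form \eqref{eq:data}, with
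\begin{equation}\label{eq:d1}
\mathfrak d_{M+2}+|\xi(0)-a|\lesssim\eps+|b|+|\ell| .
\end{equation}

At $t=0$ we have $\Psi^{a,\ell}=a\cdot e+O(|p|^2)$ and $\partial_t\Psi^{a,\ell}=\ell\cdot e+O(|p|^2r^{1-n})$. The data of the remainder differ pointwise from $f+bZ$ by $O(r|p|(\eps+|b|))$. Since $\jap{e,\varphi_\mu}=0$, it follows that
\begin{equation}\label{eq:d2}
|\alpha(0)-b|\lesssim\eps+|p|^2,\qquad \big|m(0)-\|e_1\|_{L^2}^2\,\ell\big|\lesssim\eps+|b|+|p|^2 .
\end{equation}
The data are bounded in $H^{M+2}\cap L^{2,2/5}$ and depend continuously on $p$ on compact sets. So they are continuous in $H^{M+1}\cap L^{2,1/3}$. Since $\|r^{1/4}U\|_{L^6}\lesssim\|U\|_{L^{2,1/3}}^{3/4}\|U\|_{H^M}^{1/4}$, the local theory shows that $\cN$ is continuous in $(T,p)$.

\emph{Step 2: the degree argument.} Let $\mathcal O$ be the relatively open set of $(T,p)\in[0,\infty)\times\{|p|<\rho\}$ such that $\psi^p$ exists on $[0,T]$ and $\cN(T)<\rho$. By the continuation criterion, the map
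\[
\Xi(T,p)=(\xi(T),m(T),\alpha(T))\in\R^{2n+1}
\]
is defined and continuous on $\overline{\mathcal O}$. Suppose $\Xi(T,p)=0$ at a point of $\overline{\mathcal O}$. Proposition~\ref{prop:boot} and \eqref{eq:d2} give $|b|\lesssim\eps$, and then $|\ell|\lesssim\eps$. By \eqref{eq:d1} and the same proposition, $\cN(T)\lesssim\eps$, and finally $|a|\lesssim\eps$. Since $\eps\ll\rho$, the point lies in $\mathcal O$. By homotopy invariance, the Brouwer degree of $\Xi(T,\cdot)$ at $0$, on the slice of $\mathcal O$ at time $T$, does not depend on $T$.

At $T=0$, join $\Xi(0,p)$ linearly to $(a,\|e_1\|^2\ell,b)$. By \eqref{eq:d1} and \eqref{eq:d2}, every zero of this homotopy in $|p|\le\rho$ has $|p|\lesssim\eps$, and hence $\cN(0)\lesssim\eps$. So the degree is one.

Thus for every $T$ there is a zero $p_T=O(\eps)$. Let $p$ be a limit point as $T\to\infty$. By continuous dependence and the continuation criterion, $\psi^p$ is global, $\sup_T\cN(T)\lesssim\eps$, and
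\begin{equation}\label{eq:restdecay}
|\psi^p|\le|\Psi_\xi|+|\phi|\lesssim\eps\jap t^{\frac12-\sigma}r^{1-n}+\eps\jap{t+r}^{-\sigma}\lesssim\eps\jap{t+r}^{-\vartheta}.
\end{equation}

\emph{Step 3: the original frame.} Undo the Poincar\'e transformation. The static catenoid becomes some $\cC_{a_0,\ell_0}$, with $\ell_0=-\ell$ and $|a_0|\lesssim\eps$. The part of $\{t\geq0\}$ which is not covered by $\psi^p$ is $\{0\le t<-\ell\cdot x\}\subset\Omega$. There, Lemma~\ref{lem:boost} shows that $\cM$ is within $O(\eps r^{-w})$ of $\cC_{0,0}$, which in turn is within $O(\eps r^{2-n})$ of $\cC_{a_0,\ell_0}$. Together with \eqref{eq:restdecay}, this proves \eqref{eq:conv}.

In both regions $\cM$ is a graph of size $O(\eps)$ in $C^{j+3}$ over $\cC_{a_0,\ell_0}$, by the $H^M$ bound, the equation and Lemma~\ref{lem:boost}. The last assertion follows.
\end{proof}

\section{Local Energy Decay}\label{sec:led}

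All norms in this section are taken over $[0,T]$, and all constants are independent of $T$. On $\Sigma$ or on $\R^n$, with $U=(D\phi,\pi)$, let
\begin{align*}
\|(\phi,\pi)\|_X&=\sup_t\big(\|U\|_{L^2}+\|\jap{t+r}^\sigma U\|_{L^6}+\|\jap{t+r}^\sigma\phi\|_{L^\infty}\big)+\|\jap t^\sigma r^{-5/4}U\|_{L^2L^2},\\
\|F\|_{Y_i}&=\inf\big(\|\jap{t+r}^w(DF_1',F_2')\|_{L^1H^i}+\|\jap t^\sigma r^{5/4}(DF''_1,F''_2)\|_{L^2H^i}\big).
\end{align*}
The infimum is over all splittings $F=F'+F''$ with $F'$ supported in $r\geq5$.

\begin{proposition}\label{prop:led}
There is $K=K(n)$ such that the following holds. Suppose
\begin{equation}\label{eq:modlin}
\phi_t=\pi-v\cdot e+F_1,\qquad\pi_t=L\phi+F_2,\qquad\jap{\phi,\chi e}=0,
\end{equation}
with $U\in C_tH^K$, $v$ continuous, and data of the form \eqref{eq:data}. Then
\[
\|(\phi,\pi)\|_X\lesssim\mathfrak d_K+\|F\|_{Y_K}+\|\jap t^\sigma\jap{\pi,e}\|_{L^2_t}+\jap T^\sigma|\alpha_+(\phi,\pi)(T)| .
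\]
\end{proposition}

We compare $\Sigma$ with two copies of $\R^n$. Let $\chi_\infty$ be a radial cutoff which vanishes for $r\le4$ and equals one for $r\geq5$. The operator $J$ multiplies a function on $\R^n\sqcup\R^n$ by $\chi_\infty$ and transplants it to the ends. The operator $J'$ does the reverse, so that $JJ'=\chi_\infty^2$. For $H=-L$ or $H=-\Delta_\Sigma$, and $H_0=-\Delta_{\R^n}$, put
\[
\cT=HJ-JH_0,\qquad\cT'=J'H-H_0J' .
\]
The metric of the ends is Euclidean up to $O(r^{2-2n})$, and $|\II|^2\lesssim r^{-4}r^{1-n}$. Hence
\begin{equation}\label{eq:T}
|\nabla^i\cT u|\lesssim r^{-4}\sum_{l\le i+1}|\nabla^lDu|,\qquad\text{and the same holds for }\cT' .
\end{equation}
On each end let $e^0=\chi_\infty c\,x/|x|^n$, so that $\jap{Ju,e}$ is the sum over the two ends of $\int ue^0dx$.

\subsection{Estimates in Flat Space}

\begin{lemma}\label{lem:flat}
Let $K_0=2n+2$. Suppose $u_t=p+f_1$ and $p_t=\Delta u+f_2$ on $\R^n$, with data of the form \eqref{eq:data}. Then for every $i\geq0$,
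\[
\sum_{l\le i}\|\nabla^l(u,p)\|_X+\Big\|\jap t^\sigma\!\int pe^0dx\Big\|_{L^2_t}\lesssim\mathfrak d_{i+K_0}+\|f\|_{Y_{i+K_0}} .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: kernel bounds.} Let $\mathsf m_0,\mathsf m_1$ be smooth homogeneous multipliers of degrees $0$ and $-1$, and let $S^l_t=e^{-it|\nabla|}\mathsf m_l\jap\nabla^{-K_0}$. By stationary phase, the part of the kernel of $S_t^l$ at dyadic frequency $\lambda$ is bounded by
\[
\lambda^{n-l}\jap\lambda^{-K_0}\jap{\lambda(t+|x|)}^{-\frac{n-1}2}\jap{\lambda(t-|x|)}^{-n-1}.
\]
Summing over $\lambda$, the kernel is bounded by $\jap{t+|x|}^{-\frac{n-1}2}\jap{t-|x|}^{-\frac{n+1}2+l}$. Let $k_t(x)$ denote this bound for $l=1$. The Fourier transform of $e^0$ is a symbol of order $-1$ near the origin and decays rapidly. Therefore $|\int(S^0_tg)e^0|\lesssim\int k_t|g|$.

We claim that, for $0\le\beta<1$ and $0\le\sigma_1<w_1\le\frac23$,
\begin{align}
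\|k_t(x-\cdot)\,r^{-\beta}\|_{L^2}&\lesssim\jap{t+|x|}^{-\beta},\label{eq:k1}\\
\|k_t(x-\cdot)\,r^{-5/4}\|_{L^2}&\lesssim\jap x^{5/4}\jap t^{-5/4},\label{eq:k2}\\
\|\jap t^{\sigma_1}(k_t*|g|)(x)\|_{L^2_t}&\lesssim\jap x^{w_1}\|g\|_{L^{2,w_1}}.\label{eq:k3}
\end{align}
Use polar coordinates with center $x$ and radius $\varrho$. The mean of $r^{-2\beta}$ over such a sphere is $O(\jap{|x|+\varrho}^{-2\beta})$, because $2\beta<n-1$. Integration in $\varrho$ gives \eqref{eq:k1}.

For the other two bounds, Peetre's inequality reduces matters to $x=0$. Then \eqref{eq:k2} follows by treating $\varrho\le t/2$ and $\varrho\geq t/2$ separately. For \eqref{eq:k3}, Cauchy--Schwarz on the spheres reduces the claim to the $L^2(\R_+)$ boundedness of the kernel
\[
\jap t^{\sigma_1}\jap{t-\varrho}^{-1}\varrho\jap{t+\varrho}^{-1}\jap\varrho^{-w_1}.
\]
This kernel is Hilbert--Schmidt on $\{\varrho\le t/2\}\cup\{\varrho\geq2t\}$. On the remaining set Schur's test applies, because $w_1>\sigma_1$.

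\emph{Step 2: homogeneous estimates.} Put
\[
\mathsf l_t(g)=\|r^{-5/4}S_t^0g\|_{L^2}+\|r^{1-n-5/4}S^1_tg\|_{L^2}+\Big|\int(S^0_tg)e^0\Big| .
\]
Then
\begin{align}
\|\jap{t+r}^{\sigma_1}S_t^0g\|_{L^6}+\|\jap{t+r}^{\sigma_1}S^1_tg\|_{L^\infty}&\lesssim\|g\|_{L^{2,\sigma_1}},\label{eq:h1}\\
\mathsf l_t(g)&\lesssim\jap t^{-5/4}\|g\|_{L^{2,5/4}},\label{eq:h2}\\
\|\jap t^{\sigma_1}\mathsf l_t(g)\|_{L^2_t}&\lesssim\|g\|_{L^{2,w_1}}.\label{eq:h3}
\end{align}
The $L^\infty$ bound is \eqref{eq:k1}. The $L^6$ bound follows by complex interpolation between \eqref{eq:k1}, with $\beta=\frac32\sigma_1$, and $L^2$ boundedness. For the last two terms of $\mathsf l_t$, the bounds \eqref{eq:h2} and \eqref{eq:h3} follow from \eqref{eq:k2} and \eqref{eq:k3}, since $r^{1-n}\in L^2$.

Now consider the first term of $\mathsf l_t$. If both spatial variables have size at most $t/4$, the kernel of $S^0_t$ is $O(\jap t^{-n})$. This region contributes $\jap t^{-5/4-\beta}\|g\|_{L^{2,\beta}}$, where $\beta=\frac54$ or $\beta=w_1$. Outside it, \eqref{eq:h2} follows from $L^2$ boundedness. For \eqref{eq:h3} we use the classical local energy estimate (see, e.g., \cite{MS})
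\[
\|r^{-\beta}e^{-it|\nabla|}g\|_{L^2(\R^{1+n})}\lesssim\|g\|_{L^2},\qquad\beta>\tfrac12 .
\]
It handles $|x|\geq t/4$, because $\frac54-\sigma_1>\frac12$. On a dyadic interval $t\simeq2^l$ it handles the part of $g$ supported in $r\gtrsim2^l$, with the summable factor $2^{l(\sigma_1-w_1)}$.

\emph{Step 3: Duhamel's formula.} Assume first that there is no tail. By differentiating the equation we may take $i=0$. The function $|\nabla|u+\sqrt{-1}\,p$ solves a half-wave equation with source $|\nabla|f_1+\sqrt{-1}\,f_2$. The Riesz transforms are bounded on $L^{2,\beta}$ for $0\le\beta<\frac32$. So $(\nabla u,p)$ and $u$ are given by Duhamel's formula with $S^0$ and $S^1$ respectively. The $L^2$ bound is immediate, since $\jap t^{-\sigma}L^2_t\subset L^1_t$.

For a source at time $t'$ we use $\jap{t+r}^\sigma\lesssim\jap{t-t'+r}^\sigma+\jap{t'}^\sigma$, and likewise with $r$ omitted. The data and $f'$ are then handled by \eqref{eq:h1} and \eqref{eq:h3}, with $(\sigma_1,w_1)=(\sigma,w)$ and $(0,w-\sigma)$.

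For $f''$, \eqref{eq:h1} gives the factor $1+\jap{t'}^\sigma\jap{t-t'}^{-\sigma}$, and Cauchy--Schwarz in $t'$ applies because $\sigma>\frac12$. Finally, \eqref{eq:h2} leads to the kernel $\jap t^\sigma\jap{t-t'}^{-5/4}\jap{t'}^{-\sigma}$. It is bounded on $L^2$, by Young's inequality for $t'\geq t/2$ and because it is Hilbert--Schmidt for $t'\le t/2$.

\emph{Step 4: the tail.} Let $n=3$ and write $\Gamma_\ell=\chi_1(|x|-t)\Gamma$. On the support of the cutoff, $\Gamma$ solves the wave equation and is homogeneous of degree $-1$ in $(t,x)$. Hence
\[
\Box\Gamma_\ell=2\chi_1'\,(\partial_t+\partial_{|x|}+|x|^{-1})\Gamma=2\chi_1'\,\frac{|x|-t}{|x|}\,\partial_t\Gamma=O(|\ell|r^{-3})\mathbf 1_{\{5\le|x|-t\le6\}},
\]
with the same bound for all derivatives. Its norm in $Y_i$ is $O(|\ell|)$, since $w<1$. So Step 3 applies to $u-\Gamma_\ell$.

It remains to estimate $\Gamma_\ell$ itself. It is supported in $|x|\geq t$, where $|\Gamma_\ell|\lesssim|\ell|r^{-1}$ and $|\nabla^l\partial\Gamma_\ell|\lesssim|\ell|r^{-1}\jap{|x|-t}^{-1}$. This bounds its $X$ norms. The integral $\int\partial_t\Gamma_\ell\,e^0$ tends to zero as $t\to\infty$. Its time derivative is $\int\Gamma_\ell\Delta e^0-\int(\Box\Gamma_\ell)e^0=O(|\ell|\jap t^{-3})$, because $\Delta e^0=O(r^{-8})$. So the integral is $O(|\ell|\jap t^{-2})$.
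\end{proof}

\subsection{The Resolvent on the Catenoid}
We consider two cases:
\begin{itemize}
\item $H=-L$, acting on functions with no spherical harmonics of degree one;
\item $H=-\Delta_\Sigma$, acting on radial functions.
\end{itemize}
Let $R(\lambda)=(H-\lambda^2)^{-1}$ for $0<\im\lambda\le\mu/2$.

\begin{lemma}\label{lem:res}
In both cases there is $C$ such that, in the operator norm from $L^{2,7/4}$ to $H^{2,-7/4}$,
\[
\|R(\lambda)\|\lesssim\jap\lambda^2,\qquad\|R(\lambda)-R(\lambda')\|\lesssim\jap\lambda^C|\lambda-\lambda'|^{7/10}\quad\text{for }|\lambda-\lambda'|\le1 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the flat resolvent.} Let $1<\beta<2$ and $S_t=|\nabla|^{-1}\sin(t|\nabla|)\jap\nabla^{-K_0}$. Then
\[
\|r^{-\beta}S_tr^{-\beta}\|_{L^2\to L^2}\lesssim\jap t^{-\beta}.
\]
Indeed, the kernel is $O(\jap t^{1-n})$ where both variables have size at most $t/4$. Elsewhere we use that $r^{-1}S_t$ and $S_tr^{-1}$ are bounded, by Hardy's inequality.

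Let $R_0(\lambda)=(H_0-\lambda^2)^{-1}$. We have $R_0(\lambda)\jap\nabla^{-K_0}=\int_0^\infty e^{i\lambda t}S_t\,dt$. The factor $\jap\nabla^{-K_0}$ can be removed by iterating $R_0=\jap\nabla^{-2}+(1+\lambda^2)R_0\jap\nabla^{-2}$. So on $\im\lambda\geq0$ the map $R_0:L^{2,\beta}\to H^{2,-\beta}$ is H\"older continuous with any exponent below $\beta-1$, with polynomial bounds in $\lambda$. We shall also use the identities
\begin{equation}\label{eq:intertwine}
J'R=R_0(J'-\cT'R),\qquad RJ=(J-R\cT)R_0 .
\end{equation}

\emph{Step 2: large $\lambda$.} We use multipliers similar to those in \cite[Section~2.3]{LOS}. Write $\lambda^2=\mathsf E+i\varepsilon$, with $\mathsf E$ large and $|\varepsilon|\lesssim\mathsf E^{1/2}$. After conjugation by $r^{(n-1)/2}$, the equation becomes
\[
-u''+(r^{-2}\Lambda+V_0-\lambda^2)u=g,
\]
where $\Lambda=-\Delta_{\mathbb S^{n-1}}$, $V_0=O(r^{-2})$ and $V_0'=O(r^{-3})$. Integrals are now with respect to $ds\,d\Theta$. Pairing with $u$ gives $|\varepsilon|\|u\|^2\le\int|g||u|$ and $\|u'\|^2\lesssim\mathsf E\|u\|^2+\int|g||u|$. Hence $|\varepsilon|\|u\|\|u'\|\lesssim\mathsf E^{1/2}\int|g||u|$.

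Pairing with $2\arctan(s)u'+\jap s^{-2}u$ gives
\[
\int r^{-2}|u'|^2+s^2r^{-5}|\Lambda^{1/2}u|^2\lesssim\int r^{-3}|u|^2+|g|\big(|u'|+\mathsf E^{1/2}|u|\big).
\]
Pairing with $s^2\jap s^{-4}u$ bounds $\mathsf E\int s^2r^{-4}|u|^2$ by the same right-hand side. Put $\mathsf X^2=\int r^{-2}|u'|^2+\mathsf Es^2r^{-4}|u|^2$. Writing $1=\partial_ss$ and integrating by parts near $s=0$, we find $\|r^{-1}u\|^2\lesssim\mathsf E^{-1/2}\mathsf X^2$. Thus, for large $\mathsf E$, we get $\mathsf X^2\lesssim\mathsf E^{1/4}\|rg\|\,\mathsf X$, and so $\|r^{-1}u\|\lesssim\|rg\|$. Elliptic regularity gives the first bound of the lemma for large $\lambda$.

\emph{Step 3: bounded $\lambda$.} If the first bound fails, there are $\lambda_i\to\lambda$ and $u_i$ with $\|u_i\|_{L^{2,-7/4}}=1$ and $(H-\lambda_i^2)u_i\to0$ in $L^{2,7/4}$. The $u_i$ are bounded in $H^{2,-7/4}$. By \eqref{eq:T}, \eqref{eq:intertwine} and Step 1 with $\beta=\frac32$, they are bounded in $H^{2,-3/2}$. A subsequence therefore converges in $L^{2,-7/4}$ to some $u\neq0$ with
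\[
(H-\lambda^2)u=0,\qquad J'u=-R_0(\lambda)\cT'u,\qquad\cT'u\in L^{2,9/4}.
\]
If $\im\lambda>0$, then $u\in H^2$. If $\lambda=0$, then $u\in\dot H^1$. Both are excluded by Lemma~\ref{lem:spec}, or trivially when $H=-\Delta_\Sigma$.

If $\lambda\in\R\setminus\{0\}$, then $u$ satisfies the outgoing radiation condition at both ends \cite{Ag}. Each harmonic component $u_l$ of $r^{(n-1)/2}u$ solves an ODE with an integrable real potential. So $u_l\sim c_\pm e^{\pm i\lambda s}$ as $s\to\pm\infty$. Since $\im(\bar u_lu_l')$ is constant, $|c_+|^2+|c_-|^2=0$. Hence $u=0$, a contradiction.

\emph{Step 4: H\"older continuity.} Insert $1=(1-JJ')+JJ'$ in the resolvent identity and use \eqref{eq:intertwine}. This gives an identity of the type used by Vodev \cite{Vo}:
\begin{align*}
R(\lambda)-R(\lambda')&=(\lambda^2-\lambda'^2)R(\lambda)(1-\chi_\infty^2)R(\lambda')\\
&\quad+(J-R(\lambda)\cT)\big(R_0(\lambda)-R_0(\lambda')\big)(J'-\cT'R(\lambda')).
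\end{align*}
By \eqref{eq:T}, $\cT$ and $\cT'$ map $H^{2,-7/4}$ to $L^{2,7/4}$. Step 1 with $\beta=\frac74$ concludes the proof.
\end{proof}

\begin{corollary}\label{cor:local}
In either case let $u_t=p+f_1$ and $p_t=-Hu+f_2$. If $H=-L$, assume that the data and the sources are orthogonal to $\varphi_\mu$. There is $K_1=K_1(n)$ such that for all $i\geq 0$,
\[
\|\jap t^\sigma(u,p)\|_{L^2H^{i,-7/4}}\lesssim\|(u,p)(0)\|_{H^{i+K_1,7/4}}+\|\jap t^\sigma(f_1,f_2)\|_{L^2H^{i+K_1,7/4}} .
\]
\end{corollary}
\begin{proof}
Extend the sources by zero for $t>T$. After subtracting the data multiplied by a cutoff in time, we may assume that the data vanish. For $\im\lambda>0$ the Fourier--Laplace transforms satisfy
\[
\hat u=R(\hat f_2-i\lambda\hat f_1),\qquad\hat p=-R(i\lambda\hat f_2+H\hat f_1).
\]
For $|\lambda|\geq1$, iterating $R=-\lambda^{-2}+\lambda^{-2}RH$ trades powers of $\lambda$ for spatial derivatives. So by Lemma~\ref{lem:res} and elliptic regularity, the maps $R$, $\lambda R$ and $RH$ from $H^{i+K_1,7/4}$ to $H^{i,-7/4}$ are bounded and $\frac7{10}$-H\"older, uniformly on the lines $\im\lambda=\tau\in(0,\mu/2]$. Since $\sigma<\frac7{10}$, such maps are bounded multipliers on Hilbert space valued $H^\sigma(\R)$, as one sees from the difference quotient form of the norm. Apply Plancherel's theorem and let $\tau\to0$.
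\end{proof}

\subsection{Proof of Proposition~\ref{prop:led}}
Let $\mathfrak R$ denote the right-hand side of the estimate. Each step below loses a number of derivatives which depends only on $n$. We write $i$ for a large order which decreases accordingly, and we take $K$ larger than the total loss.

\emph{Step 1: reduction to localized sources.} Let $(u,p)$ solve the flat system with data $J'(\phi,\pi)(0)$ and source $J'F$. Lemma~\ref{lem:flat} applies to it. The remainder $(\tilde\phi,\tilde\pi)=(\phi-Ju,\pi-Jp)$ has compactly supported data and solves \eqref{eq:modlin} with the sources
\[
f_1=(1-\chi_\infty^2)F_1,\qquad f_2=(1-\chi_\infty^2)F_2-\cT u .
\]
Here $(1-\chi_\infty^2)F'=0$. By \eqref{eq:T} and Lemma~\ref{lem:flat},
\begin{equation}\label{eq:rem}
\|\jap t^\sigma(f_1,f_2)\|_{L^2H^{i,11/4}}+\|\jap t^\sigma\jap{\tilde\pi,e}\|_{L^2_t}+\jap T^\sigma|\alpha_+(\tilde\phi,\tilde\pi)(T)|\lesssim\mathfrak R .
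\end{equation}
We claim that
\begin{equation}\label{eq:remlocal}
\|\jap t^\sigma(D\tilde\phi,\tilde\pi)\|_{L^2H^{i,-7/4}}+\|\jap t^\sigma v\|_{L^2_t}\lesssim\mathfrak R .
\end{equation}

\emph{Step 2: harmonics of degree other than one.} The coordinates $\alpha_\pm$ of the remainder satisfy $\dot\alpha_\pm=\pm\mu\alpha_\pm+\alpha_\pm(f_1,f_2)$. Integrate the first equation backward from $T$ and the second forward from $0$. By \eqref{eq:rem} and Young's inequality, $\|\jap t^\sigma\alpha_\pm\|_{L^2_t}\lesssim\mathfrak R$. Corollary~\ref{cor:local} controls the part orthogonal to $\varphi_\mu$.

\emph{Step 3: harmonics of degree one.} Let $\bar\phi,\bar\pi,\bar f_1,\bar f_2$ be the coefficients of one of the $\Theta^l$. They are functions of $(t,s)$, and by \eqref{eq:darboux}
\[
\bar\phi_t=\bar\pi-v_lr^{1-n}+\bar f_1,\qquad\bar\pi_t=\partial_s\dv\bar\phi+\bar f_2 .
\]
The quantity $\bar m=\int\bar\pi\,ds$ is a constant multiple of $\jap{\tilde\pi,e_l}$, and $\partial_t\bar m=\int\bar f_2\,ds$. Fix $\zeta\in C_c^\infty(\R)$ with $\int\zeta=1$, and put
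\[
g=\dv\bar\phi,\qquad\omega=\int_{-\infty}^s(\bar\pi-\bar m\zeta),\qquad\Phi=\int_{-\infty}^s\big(\bar f_2-(\partial_t\bar m)\zeta\big).
\]
Both $\omega$ and $\Phi$ vanish at $s=\pm\infty$. So Hardy's inequality gives $\|\Phi\|_{H^{i,7/4}}\lesssim\|\bar f_2\|_{H^{i,11/4}}$. Since $\dv r^{1-n}=0$,
\begin{equation}\label{eq:potential}
\omega_t=g+\Phi,\qquad g_t=\Delta_\Sigma\omega+\dv(\bar f_1+\bar m\zeta).
\end{equation}
This is the radial wave equation for $\Delta_\Sigma$, with compactly supported data. Corollary~\ref{cor:local} and \eqref{eq:rem} bound $\omega$ and $g$, and hence $\bar\pi=\partial_s\omega+\bar m\zeta$.

Next, $\bar\phi=r^{1-n}\big(c_0(t)+\int_0^sr^{n-1}g\big)$. The orthogonality condition $\int\chi\bar\phi\,ds=0$ determines $c_0(t)$ from the values of $g$ in $r\le2$. Hardy's inequality then gives $\|\bar\phi\|_{L^{2,-11/4}}\lesssim\|g\|_{L^{2,-7/4}}$, and derivatives of $\bar\phi$ are recovered from $g$. Differentiating the orthogonality condition in $t$ bounds $v_l$ in terms of $\bar\pi$ and $\bar f_1$. This proves \eqref{eq:remlocal}.

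\emph{Step 4: conclusion.} The pair $J'(\tilde\phi,\tilde\pi)$ solves the flat system with the sources
\[
J'(f_1-v\cdot e)\qquad\text{and}\qquad J'f_2-\cT'\tilde\phi .
\]
We have $De\in H^{i,5/4}$, because $n-\frac54>\frac n2$. By \eqref{eq:T}, \eqref{eq:rem} and \eqref{eq:remlocal}, the sources are $O(\mathfrak R)$ in $Y_{K_0}$. So Lemma~\ref{lem:flat} bounds $\chi_\infty^2(\tilde\phi,\tilde\pi)$ in $X$. On $r\le5$, \eqref{eq:remlocal} and the equation bound $(\tilde\phi,\tilde\pi)$ and its time derivative in $\jap t^{-\sigma}L^2_tH^i$. The suprema in time then follow from the fundamental theorem of calculus. \qed

\section{Parameter Control and the Proof of Proposition~\ref{prop:boot}}\label{sec:close}

\subsection{The Parameters}
Differentiating the orthogonality condition gives $\jap{\cH_\pi,\chi e_l}=v\cdot\jap{e_\xi,\chi e_l}$. Since $|\cH_\pi|\lesssim|\pi|$ and $\xi(T)=0$,
\begin{equation}\label{eq:xi}
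|v|\lesssim\|r^{-5/4}U\|_{L^2},\qquad|\xi(t)|\lesssim\jap t^{\frac12-\sigma}\|\jap t^\sigma r^{-5/4}U\|_{L^2L^2}\le\rho\jap t^{\frac12-\sigma}.
\end{equation}
Next, because $\Psi_\xi$ is static,
\[
\dot m=\jap{\pi,v\cdot\partial_\xi e_\xi}-\int De_\xi\cdot\big(\cH_q(D\Psi_\xi+D\phi,\pi)-\cH_q(D\Psi_\xi,0)\big).
\]
The part of the last integral which is linear in $U$ vanishes, by \eqref{eq:Psi} and because $\cH$ is even in $\pi$. Both $\partial_\xi e_\xi$ and $De_\xi$ are $O(r^{-n})$. Hence $|\dot m|\lesssim\|r^{-5/4}U\|_{L^2}^2$, and $m(T)=0$ gives $|m(t)|\lesssim\rho^2\jap t^{-2\sigma}$. Also $|\jap{\pi,e}-m|\lesssim|\xi|\,\|r^{-5/4}U\|_{L^2}$. As $\sigma>\frac12$, we conclude that
\begin{equation}\label{eq:m}
|m(0)|+\|\jap t^\sigma\jap{\pi,e}\|_{L^2_t}\lesssim\rho^2 .
\end{equation}

\subsection{The Nonlinear Terms}
Let $[U](t,y)$ be the supremum of $\sum_{i\le K+2}|\nabla^iU|$ over the unit ball $B$ centered at $y$. By the choice of $M$,
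\[
[U]\lesssim\|U\|_{L^2(B)}^{1-\theta}\|U\|_{H^M(B)}^\theta .
\]
Multiply by the weights and use H\"older's inequality in space and time. This gives
\begin{equation}\label{eq:interp}
\|\jap t^{\sigma-2\theta}r^{-5/4}[U]\|_{L^2_t(L^2\cap L^\infty)}+\sup_t\|\varpi^{1-\theta}[U]\|_{L^6\cap L^\infty}\lesssim\rho .
\end{equation}
Note that $\sigma-2\theta>\frac12$ by \eqref{eq:exponents}.

The pair $(\phi,\pi)$ solves \eqref{eq:modlin} with
\[
F_1=\cG_\pi-v\cdot(e_\xi-e),\qquad F_2=-D^*\cG_q,\qquad\cG=\cH'(D\Psi_\xi+D\phi,\pi)-\cH'(D\Psi_\xi,0)-A_0U .
\]
Split $\cG=\cG^1+\cG^2$, where $\cG^1=(\cH''(D\Psi_\xi,0)-A_0)U$. By \eqref{eq:cubic} and \eqref{eq:Psi}, for $i\le K+1$,
\[
|\nabla^i\cG^1|\lesssim|\xi|r^{1-2n}[U],\qquad|\nabla^i\cG^2|\lesssim r^{1-n}[U]^2+[U]^3 .
\]
Let $F'$ be the contribution of $\chi_1(r)\cG^2$, and let $F''$ be the rest.

In $F''$, the term $\cG^1$ contributes at most $\rho\|\jap t^{1/2}r^{-5/4}[U]\|_{L^2L^2}\lesssim\rho^2$, by \eqref{eq:xi} and \eqref{eq:interp}. The term $v\cdot(e_\xi-e)$ contributes $O(\rho^2)$, since $D(e_\xi-e)=O(|\xi|r^{-n-1})$. So does the compactly supported part of $\cG^2$, by \eqref{eq:interp}.

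For $F'$ we use $\jap{t+r}^wr^{1-n}\lesssim\jap t^wr^{-5/4}$ and $\jap{t+r}^w\lesssim\varpi^{3(1-\theta)}\jap t^{w-3\sigma(1-\theta)}$. They give
\begin{align*}
\|\jap{t+r}^wr^{1-n}[U]^2\|_{L^1L^2}&\lesssim\rho^2\,\|\jap t^{w-2\sigma+3\theta}\|_{L^2_t},\\
\|\jap{t+r}^w[U]^3\|_{L^1L^2}&\lesssim\rho^3\,\|\jap t^{w-3\sigma(1-\theta)}\|_{L^1_t}.
\end{align*}
Both time integrals are finite by \eqref{eq:exponents}. Thus $\|F\|_{Y_K}\lesssim\rho^2$. Proposition~\ref{prop:led}, \eqref{eq:terminal} and \eqref{eq:m} now yield
\begin{equation}\label{eq:low}
\|(\phi,\pi)\|_X\lesssim\mathfrak d_M+\rho^2 .
\end{equation}
Since $\varpi\lesssim\jap{t+r}^\sigma$, this and \eqref{eq:xi} prove the first estimate of Proposition~\ref{prop:boot}, apart from the $H^M$ norm. Finally $\dot\alpha=\mu\alpha+\alpha_+(F_1,F_2)=\mu\alpha+O(\rho^2)$ and $\alpha(T)=0$. Therefore $|\alpha(0)|\lesssim\rho^2$.

\subsection{The Top Order Energy}
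By approximation we may assume that the solution is smooth. Use \eqref{eq:ham} to eliminate time derivatives. For $i\geq1$, $\partial_t^iP$ then becomes a differential expression of order $i$ in $P$ which vanishes on every static solution $(D\Psi_\xi,0)$. At each fixed time it is therefore a sum of products
\[
\nabla^{i_1}U\cdots\nabla^{i_l}U,\qquad l\geq1,\quad i_1+\dots+i_l\le i,
\]
with coefficients that are smooth bounded functions of $(y,\xi,U)$. Put $W=\partial_t^MP$. By Moser estimates,
\[
\|W-(DL^{M/2}\phi,L^{M/2}\pi)\|_{L^2}\lesssim\rho\|U\|_{H^M},\qquad\|\partial_t^M\psi\|_{L^2}\lesssim\|U\|_{H^{M-1}} .
\]
Let $A=\cH''(P)=A_0+O(\rho)$. Elliptic regularity and interpolation now give
\begin{equation}\label{eq:topcoercive}
\|U\|_{H^M}^2\lesssim\int A(W,W)+C\|U\|_{L^2}^2,\qquad\|W\|_{L^2}\lesssim\|U\|_{H^M}.
\end{equation}

The pair $\partial_t^M(\psi,\pi)$ solves \eqref{eq:lin} with $G_1=\mathcal R_\pi$ and $G_2=-D^*\mathcal R_q$. Here $\mathcal R=\partial_t^M\cH'(P)-AW$ is a sum of terms
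\[
\cH^{(l+1)}(P)(\partial_t^{i_1}P,\dots,\partial_t^{i_l}P),\qquad l\geq2,\quad i_1,\dots,i_l\geq1,\quad i_1+\dots+i_l=M .
\]
So $(DG_1,G_2)$ is a sum of products of at least two derivatives of $U$, each of order at most $M$, with total order at most $M+1$. By \eqref{eq:cubic}, each product has either a coefficient $O(r^{1-n})$ or a third factor. Apply the Gagliardo--Nirenberg inequality on unit balls and sum the squares. With $\Upsilon(t)=\|r^{1-n}[U]\|_{L^\infty}+\|[U]\|_{L^\infty}^2$, we obtain
\[
\|(DG_1,G_2)\|_{L^2}\lesssim\Upsilon\|U\|_{H^M},\qquad\|A_t\|_{L^\infty}\lesssim\Upsilon .
\]
By \eqref{eq:interp}, $\int\Upsilon\,dt\lesssim\rho$. Hence \eqref{eq:energy} and \eqref{eq:topcoercive} give
\[
\sup_t\|U\|_{H^M}^2\lesssim\mathfrak d_M^2+\sup_t\|U\|_{L^2}^2+\rho\sup_t\|U\|_{H^M}^2 .
\]
The last term can be absorbed, and \eqref{eq:low} completes the proof of Proposition~\ref{prop:boot}. \qed

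\section{The Stable Manifold and the Proof of Theorem~\ref{thm:main}}\label{sec:manifold}

In this section we use the original time slices and write solutions as $\cM_t=\ell t+\Sigma[\psi(t)]$, with $\ell$ fixed and small. Then $V=\mathsf n\psi_t+\ell\cdot\nu_\psi$. The equation is \eqref{eq:ham} with $\cH$ replaced by
\[
\cH^\ell=\cH-\pi\,\mathsf n^{-1}\ell\cdot\nu_\psi ,
\]
and the data are unchanged. The difference $\cH^\ell-\cH$ is $O(|\ell|)$ together with all its derivatives. The local theory is the same, so a solution which stays small in $W^{1,\infty}$ keeps $P\in C_tH^{M_0}$.

\subsection{Invariant Cones}
For a pair $u=(\psi,\pi)$ write $W=(D\psi,\pi)$, $\|u\|_i=\|W\|_{H^i}$ and $\alpha=\alpha_+(u)$. Let $i$ be even. We call $u(t)$ \emph{$(i,\eta,g)$-admissible} if there is a symmetric matrix $A$ with $\|A-A_0\|_{W^{1,\infty}_{t,y}}\le\eta$ such that each $L^lu$, $0\le l\le i/2$, solves \eqref{eq:lin} with
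\[
\|(DG_1,G_2)\|_{L^2}\le\eta\|u\|_i+g(t).
\]

Suppose $P_1,P_2$ are two solutions with $|\ell|+\|P_1\|_{C^{j+1}}+\|P_2\|_{C^1}\le\eta$ on each slice. Then their difference is $(j,C\eta,0)$-admissible, with $A=(\cH^\ell)''(P_2)$. Indeed, $L$ commutes with the system for $A_0$. When $2l+1$ derivatives fall on $(\cH^\ell)'(P_2)-(\cH^\ell)'(P_1)-A_0W$, the top order term is $(A-A_0)\nabla^{2l+1}W$. The remaining terms are $O(\eta\|W\|_{H^j})$ in $L^2$ by Moser estimates.

In the same way, for even $i\le j$, a solution of the linearization at $P_1$ with source $G$ is $(i,C\eta,C\|G\|_i)$-admissible.

\begin{lemma}\label{lem:cone}
Given an even $i\geq0$ and $\lambda\in(0,\mu/20]$, there are $C,C_1,\eta_0>0$ with the following property. If $u$ is $(i,\eta,g)$-admissible and $\eta\le\eta_0$, there is a quadratic form $I=I_t$ such that $I_t(Z)\le\frac14$ and, along $u$,
\begin{equation}\label{eq:I}
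C^{-1}\|u\|_i^2\le I\le C\|u\|_i^2,\qquad\dot I\le\lambda I+\lambda\alpha^2+Cg^2,\qquad|\dot\alpha-\mu\alpha|\le C(\eta\sqrt I+g).
\end{equation}
Suppose also that $g\le\mathsf Ke^{\lambda't}$ with $\lambda\le\lambda'\le\mu/4$. Then the cone
\[
\alpha^2>I+C_1\mathsf K^2e^{2\lambda't}
\]
is forward invariant. Inside it, $\|u\|_i\lesssim|\alpha|$, and $|\alpha|$ grows at an exponential rate of at least $\mu-\lambda$. As long as $u$ has not entered it, $\|u(t)\|_i\lesssim(\|u(0)\|_i+\mathsf K)e^{2\lambda't}$.
\end{lemma}
\begin{proof}
For a small $\kappa>0$ put
\[
I^0(u)=\int A(W,W)-4\mu^2\alpha_+\alpha_-+\alpha_-^2+\kappa^2|\jap{\psi,\chi e}|^2+\kappa^2\alpha_+^2,\qquad I(u)=\sum_{l\le i/2}I^0(L^lu).
\]
The first two terms of $I^0$ add up to $\|\pi^\perp\|^2-\jap{L\psi^\perp,\psi^\perp}+O(\eta\|W\|_{L^2}^2)$. For $\eta\ll\kappa^2$, \eqref{eq:coercive} and elliptic regularity give the first bound in \eqref{eq:I}. Also $I(Z)=O(\kappa^2)$.

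Up to errors of size $O(\eta\|u\|_i+g)$ we have $\dot\alpha_\pm=\pm\mu\alpha_\pm$ and $\frac d{dt}\jap{\psi,\chi e}=\jap{\pi^\perp,\chi e}$. The same holds for $L^lu$, and $\alpha_+(L^lu)=\mu^{2l}\alpha$. With \eqref{eq:energy} this gives
\[
\dot I\le C\kappa I+C\kappa^2\alpha^2+C_\kappa(\eta I+g\sqrt I).
\]
Choosing first $\kappa$ and then $\eta_0$, we obtain \eqref{eq:I}.

Let $\mathsf S^2=I+C_1\mathsf K^2e^{2\lambda't}$. For $C_1$ large and $\eta_0$ small,
\[
\tfrac d{dt}\mathsf S^2\le3\lambda'\mathsf S^2+\lambda\alpha^2,\qquad|\dot\alpha-\mu\alpha|\le\lambda\mathsf S .
\]
If $\alpha^2\geq\mathsf S^2$, then $\frac d{dt}\alpha^2\geq2(\mu-\lambda)\alpha^2\geq\frac d{dt}\mathsf S^2$. If $\alpha^2\le\mathsf S^2$, then $\frac d{dt}\mathsf S^2\le4\lambda'\mathsf S^2$. The remaining assertions follow.
\end{proof}

We fix $\lambda$ small depending on $k$, then $\delta$ small, and then $\eps_0\le\delta^2$. All applications of Lemma~\ref{lem:cone} below have $\eta\lesssim\delta$.

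\subsection{Uniqueness and Lipschitz Dependence}
Let $\cM^1,\cM^2$ be two solutions given by Proposition~\ref{prop:exist}, with data $f_l+b_lZ$ and final velocities $\ell_l$, $l=1,2$. Put $d=\|f_2-f_1\|_\cZ$. Work with $\ell=\ell_1$, and let $u$ be the difference of the two solutions. Let $T_*=\delta/|\ell_2-\ell_1|\in(0,\infty]$. On $[0,T_*]$,
\[
\psi_1=O(\eps_0),\qquad\psi_2=\Psi_{(\ell_2-\ell_1)t}+O(\eps_0),\qquad\pi_1,\pi_2=O(\eps_0)\qquad\text{in }C^{j+2}.
\]
So $u$ is $(j,C\delta,0)$-admissible. Since $\jap{e,\varphi_\mu}=0$, we have $|\alpha|\lesssim\delta^2$ on this interval. If $T_*<\infty$, we also have $\|u(T_*)\|_j\gtrsim\delta$.

It follows that $u$ never enters the cone on $[0,T_*]$. Otherwise we would get $\delta\lesssim\delta^2$ when $T_*<\infty$, and unbounded $\alpha$ when $T_*=\infty$. At $t=0$ this gives $(b_2-b_1)^2\le Cd^2+\frac12(b_2-b_1)^2$. Hence $b$ in Proposition~\ref{prop:exist} is unique. We call it $h(f)$, and $h$ is Lipschitz. Moreover,
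\begin{equation}\label{eq:diff}
\|u(t)\|_j\lesssim de^{2\lambda t}\quad\text{on }[0,T_*],\qquad\text{so that}\qquad T_*\geq\frac1{2\lambda}\log\frac{\delta}{Cd}.
\end{equation}
Part (i) of Theorem~\ref{thm:main} is now Proposition~\ref{prop:exist}.

\subsection{Higher Regularity}
Consider the linearization at $\cM^1$, with a source bounded by $\mathsf Ke^{\lambda't}$ in $\|\cdot\|_i$ and with data $f+bZ$, where $\alpha_+(f)=0$. The set of $b$ for which the solution enters the cone with $\alpha>0$ is open and nonempty. So is the corresponding set for $\alpha<0$, and the two sets are disjoint. Hence for some $b$ the solution never enters the cone. For this $b$,
\[
|b|\lesssim\|f\|_i+\mathsf K,\qquad\|u(t)\|_i\lesssim(\|f\|_i+\mathsf K)e^{2\lambda't}.
\]
Only one $b$ gives growth $O(e^{\mu t/2})$, because the homogeneous solution with data $Z$ starts in the cone. So this $b$ depends linearly on $f$ and the source.

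We use this to construct $u_1,\dots,u_k$. Let $u_1$ solve the homogeneous linearized equation, with data $f_2-f_1+h_1Z$. For $l\geq2$ let $u_l$ solve the linearized equation with data $h_lZ$. Its source consists of the nonlinear terms of degree $l$ in the Taylor expansion of the equation at $\cM^1$ in $u_1+\dots+u_{l-1}$, where $u_{l'}$ is counted with degree $l'$. At each stage $h_l$ is chosen as above. Each source costs one derivative, and all the Sobolev spaces involved are algebras. By induction, $h_l$ is a bounded homogeneous polynomial of degree $l$ in $f_2-f_1$, and
\[
\|u_l(t)\|_{j-2l+2}\lesssim d^le^{C_k\lambda t}.
\]
We may take $C_k\geq2$ independent of $\lambda$, and we require $(k+1)C_k\lambda\le\mu/8$.

Let $d$ be small and $T=(4C_k\lambda)^{-1}\log(1/d)$. By \eqref{eq:diff}, $T\le T_*$. On $[0,T]$ all the $u_l$ are $O(d^{3/4})$. The sum of the first solution and $u_1+\dots+u_k$ solves the equation up to an error bounded by $g=Cd^{k+1}e^{(k+1)C_k\lambda t}$ in $\|\cdot\|_0$. So $u^\sharp=u-\sum u_l$ is $(0,C\delta,g)$-admissible. The matrix $A$ is here the average of $(\cH^\ell)''$ over the segment joining the exact and the approximate solution. The data of $u^\sharp$ are $b^\sharp Z$, with
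\[
b^\sharp=h(f_2)-h(f_1)-h_1-\dots-h_k .
\]
If $|b^\sharp|\gg d^{k+1}$, then $u^\sharp$ starts in the cone. In that case $|b^\sharp|e^{\mu T/2}\lesssim\|u^\sharp(T)\|_0\lesssim1$, while $e^{-\mu T/2}\le d^{k+1}$. Hence $|b^\sharp|\lesssim d^{k+1}$ in all cases.

Thus $h$ has a Taylor expansion of order $k$ at every point, with a uniform $O(d^{k+1})$ remainder. Comparing the expansions at two points at distance $d$, on a ball of radius $d$, shows that the coefficients are locally Lipschitz. By the converse of Taylor's theorem \cite{AR}, $h\in C^k$. At $f_1=0$ we have $h(0)=0$, and $h_1=0$ because $\alpha_+$ then satisfies $\dot\alpha_+=\mu\alpha_+$ exactly. So $|h(f)|\lesssim\|f\|_\cZ^2$.

\subsection{Solutions Off the Manifold}
Let $\cM^1$ have data $f+h(f)Z$, let $\cM^2$ have data $f+bZ$ with $b\ne h(f)$, and take $\ell=\ell_1$. The difference $u$ starts in the cone, at $(b-h(f))Z$. As long as $\|u\|_j\le C_*\delta$, it is $(j,C\delta,0)$-admissible. Then $\|u\|_j\le C'|\alpha|$, with $C'$ independent of $C_*$, and $\dot\alpha=(\mu+O(\delta))\alpha$. Take $C_*=2C'$. By continuity, $\cM^2$ exists until $|\alpha|=\delta$, and this happens at the time $T$ stated in (ii).

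The pair $u-\alpha Z$ has zero data and zero unstable coordinate. It is $(j,C\delta,C\delta|\alpha|)$-admissible. By \eqref{eq:I}, at time $T$ it satisfies
\[
\|u-\alpha Z\|_j^2\lesssim\int_0^Te^{\lambda(T-t)}\delta^2\alpha(t)^2\,dt\lesssim\delta^4 .
\]
Since $\psi_1=O(\eps_0)$, we get $\|\psi_2(T)\mp\delta\varphi_\mu\|_{C^1}\lesssim\delta^2$.

The horizontal projection of $\cM^2_T$ is therefore within $O(\delta^2)$ of the exterior of a ball of diameter $2\pm2\delta\varphi_\mu|_{s=0}$. The horizontal projection of any $\cC_{a,\ell}(T)$ is the exterior of an ellipsoid of diameter $2$. So the Hausdorff distance is $\gtrsim\delta$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Sharpness of the Dimension and of the Weight}\label{sec:sharp}

\subsection{Proof of Theorem~\ref{thm:2d}}
Here $n=2$, $Q=\operatorname{arccosh}|x|$, and $c=1+\frac12|x|^{-2}+O(|x|^{-4})$. Let $R=R_0+1+t$ and $\gamma=(1-V^2)^{-1/2}$. A superscript $R$ denotes intersection with the cylinder $\{r\le R\}$.

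The tangential part of an ambient Killing field is divergence free on $\cM$. On the boundary of the cylinder, $\cM$ is static and rotationally symmetric, so the fluxes for time translation, horizontal translations and horizontal boosts vanish. This gives the conservation of $E$ and $\mathbf P$, and also
\begin{equation}\label{eq:center}
\int_{\cM_t^R}x\,\gamma\,dA=t\mathbf P+\mathrm{const}.
\end{equation}

Fix a large $t$, and write $d=d(t)$, $\xi=\xi(t)$ and $\Sigma_\xi=\Sigma+\xi$. Points of $\Sigma$ with $r=R$ belong to $\cM_t$. Comparing heights at $x=-R\xi/|\xi|$ gives $\log(1+|\xi|/R)\lesssim d$, and hence $|\xi|\lesssim dR$. The expansion of $c$ then yields
\begin{equation}\label{eq:moments}
\operatorname{area}\Sigma_\xi^R=\operatorname{area}\Sigma^R+O(d),\qquad\int_{\Sigma_\xi^R}x\,dA=|\mathbb S^1|\,\xi\log R+O(dR).
\end{equation}
Indeed, the flat part of the area element contributes equally to the two areas, and it contributes $O(|\xi|)$ to the moment. The excess $c-1$, over the two sheets, has mass $|\mathbb S^1|\log R+O(1)$ and is symmetric about $\xi$. Finally, the discs of radius $R$ about $0$ and $\xi$ differ by a set of area $O(R|\xi|)$, on which $c-1=O(R^{-2})$.

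Extend the unit normal of $\Sigma_\xi$ to a smooth unit vectorfield $\mathbf n$ on a tubular neighborhood of fixed width. We choose $\mathbf n$ independent of $z$ near each sheet for $|x-\xi|\geq3$. The sheets are minimal graphs, so $\dv\mathbf n=0$ there. The horizontal part of $\mathbf n$ is $O(|x-\xi|^{-1})$.

The surface $\cM_t$ is connected and properly embedded, lies within distance $d$ of $\Sigma_\xi$, and equals $\Sigma$ near infinity. So it separates the two components of the complement of the $d$-neighborhood of $\Sigma_\xi$, and the region between $\cM_t$ and $\Sigma_\xi$ lies in this neighborhood. On $r=R$ this region is bounded by strips of total area $O(dR)$, where the horizontal part of $\mathbf n$ is $O(R^{-1})$. Apply the divergence theorem in this region to $\mathbf n$ and to $x^l\mathbf n$. We obtain
\[
\int_{\cM^R_t}\mathbf n\cdot\nu_t\,dA=\operatorname{area}\Sigma^R_\xi+O(d),\qquad\int_{\cM^R_t}x\,(\mathbf n\cdot\nu_t)\,dA=\int_{\Sigma^R_\xi}x\,dA+O(dR).
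\]

By the first identity and \eqref{eq:moments}, the measure $(\gamma-\mathbf n\cdot\nu_t)\,dA$ on $\cM_t^R$ has total mass $E+O(d)$. This measure is nonnegative, so its first moment has length at most $R(E+O(d))$. Combining this with the second identity, \eqref{eq:center} and \eqref{eq:moments}, we find
\[
\big|t\mathbf P-|\mathbb S^1|\,\xi\log R\big|\le R(E+Cd)+O(1).
\]
Dividing by $t$ proves \eqref{eq:drift}.

Now let $|\mathbf P|>E$. If $\ell\neq0$, then at spatial infinity in the direction of $\ell$ the heights of $\cC_{a,\ell}(t)$ and $\cM_t$ differ by $-\frac12\log(1-|\ell|^2)>0$, for every $t$. If $\ell=0$, apply \eqref{eq:drift} with $\xi\equiv a$. It shows that the lower limit of the distance is at least $\min\{d_0,(|\mathbf P|-E)/C\}>0$. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
Let $n=3$ and $f=(\psi_0,0)$, where $\psi_0=u_0(s)\Theta^1$ and $u_0\in C_c^\infty$. We claim that the final position for the stable data $\eps f+h(\eps f)Z$ satisfies
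\begin{equation}\label{eq:offset}
\lim_{\eps\to0}\frac{a_0}{\eps}=\frac{\jap{\psi_0,e}}{\|e_1\|_{L^2}^2}.
\end{equation}

The linear solution with data $f$ has the form $u(t,s)\Theta^1$. As in \eqref{eq:potential}, $u_t=\partial_s\omega$, where $\omega$ solves the radial wave equation with data $(0,\dv u_0)$. By Corollary~\ref{cor:local}, $\omega$ is integrable in time, locally in space. Its integral is $\omega_\infty=\lim_{\tau\to0}R(i\tau)\dv u_0$. By \eqref{eq:intertwine}, $\omega_\infty\in\dot H^1$, and $-\Delta_\Sigma\omega_\infty=\dv u_0$.

So $u(t)$ converges locally to $u_0+\partial_s\omega_\infty$. This limit is divergence free, and hence equals $c_1r^{-2}$ for a constant $c_1$. Since $\omega_\infty$ vanishes at both ends, integration in $s$ gives
\[
c_1=\frac{\int u_0\,ds}{\int r^{-2}\,ds}=\frac{\jap{\psi_0,e_1}}{\|e_1\|_{L^2}^2}.
\]

Since $h(\eps f)=O(\eps^2)$, on bounded time intervals the nonlinear solution is $\eps u\Theta^1+O(\eps^2)$. By \eqref{eq:conv}, every limit point $(a',\ell')$ of $(a_0,\ell_0)/\eps$ therefore satisfies
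\[
|u\Theta^1-(a'+\ell't)\cdot e|\lesssim_f\jap t^{-\vartheta}\qquad\text{on }r\le2 .
\]
Letting $t\to\infty$ gives $\ell'=0$ and \eqref{eq:offset}.

Finally take $u_0=\sum_{l=1}^{l_0}2^{-l}\zeta(2^{-l}s)$, with $0\le\zeta\in C_c^\infty((1,2))$ not identically zero. Then $\jap{\psi_0,e_1}\simeq l_0$, whereas $\|D\psi_0\|_{H^{M_0,w'}}\lesssim\sqrt{l_0}$ for $w'\le\frac12$. Let $\eps\to0$ and then $l_0\to\infty$. \qed

\end{document}
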